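# Counting perfect matchings in dense hypergraphs: the approximation threshold and an asymptotic formula

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all $1\le d<k$ we give a fully polynomial randomized approximation scheme (FPRAS) for the number of perfect matchings in $k$-graphs whose relative minimum $d$-degree is at least a fixed $\delta>1-(1-1/k)^{k-d}$. For $k\ge3$ this threshold is optimal unless NP = RP. Above the Dirac threshold we also determine the number of perfect matchings up to a factor $1+o(1)$, which answers a question of Kwan, Safavi and Wang. Both results extend to bounded edge weights and to $F$-factors.

## 1. Introduction

### Previous results

Consider $k$-graphs $H$ on $n\in k\mathbb N$ vertices with minimum $d$-degree $\delta_d(H)\ge\delta\binom{n-d}{k-d}$.

The *decision* problem for perfect matchings is well understood. For $k\ge3$, Szymańska [17] showed that it is NP-complete when $\delta<1-(1-1/k)^{k-d}$. Keevash, Knox and Mycroft [11] conjectured that it is in P above this value, and proved this for $d=k-1$. Gan and Han [7] reduced the conjecture to determining the threshold for perfect fractional matchings. That threshold is now known, by [1] and the proof of Feige's conjecture [6]; see [16, Theorem 1].

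Much less is known about *counting* when $k\ge3$.

- Kwan, Safavi and Wang [12], extending Cuckler and Kahn [4], showed that above the Dirac threshold there are $\exp(h-(1-1/k)n+O(n^{1-c}))$ perfect matchings. Here $h$ is the maximum entropy of a perfect fractional matching. They asked how sharp an estimate the entropy can give.
- For the complete $k$-graph with positive weights within a constant factor of each other, Barvinok and Samorodnitsky [3] obtained the corresponding estimate up to a factor $n^{O(1)}$.
- Barvinok [2] gave a quasi-polynomial approximation scheme for complete partite hypergraphs with weights close to 1.

To my knowledge, no FPRAS was known for any $k\ge3$ and any $\delta<1$.

For graphs the picture is different. There is an FPRAS for all graphs, due to OpenAI (see [14]), and a deterministic scheme above the Dirac threshold, due to Yi [18]. Determinantal asymptotics for permanents go back to McCullagh [15]. I claim no novelty for $k=2$.

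### New results

**Theorem 1.** *Let $k\ge3$ and $1\le d<k$. For every fixed $\delta>1-(1-1/k)^{k-d}$ there is an FPRAS for the number of perfect matchings in $k$-graphs with $\delta_d(H)\ge\delta\binom{n-d}{k-d}$. For $\delta<1-(1-1/k)^{k-d}$ there is none unless NP = RP.*

The second sentence follows at once from [17]. We prove the first in a more general setting.

Fix an $r$-graph $F$ on $k$ vertices, $1\le d<r\le k$, $\gamma>0$ and $\Lambda\ge1$. Let $G$ be an $r$-graph on a set $V$ of $n\in k\mathbb N$ vertices, and put
$$\delta(U)=\delta_d(G[U])\Big/\binom{|U|-d}{r-d}\qquad(U\subseteq V).$$
Let $H$ be the $k$-graph of those $k$-sets that contain a copy of $F$. Give its edges weights $w_e\in[1/\Lambda,\Lambda]$, and write $w(M)=\prod_{e\in M}w_e$. Let $\Phi(U)$ be the sum of $w(M)$ over the perfect matchings of $H[U]$.

If $F$ is a single edge, then $H=G$. If $w_e$ is the number of copies of $F$ on $e$, then $\Phi(V)$ counts the $F$-factors of $G$.

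Let $\delta^*$ be the infimum of those $\delta$ for which $\delta(V)\ge\delta$ forces a perfect fractional matching in $H$ for all large $n\in k\mathbb N$. Define the Dirac threshold $\delta^D$ in the same way using perfect matchings. When $F$ is an edge, [1, 6, 16] give
$$\delta^*=1-(1-1/k)^{k-d},\qquad \delta^D=\max\{1/2,\delta^*\}.$$
For $K_k$-factors in graphs, $\delta^*=\delta^D=1-1/k$ by the Hajnal–Szemerédi theorem [8].

Let $h(U)$ be the maximum of $\sum_e x_e\log(w_e/x_e)$ over perfect fractional matchings $x$ of $H[U]$, and put
$$Z(U)=\exp\big(h(U)-(1-1/k)|U|\big).$$

**Theorem 2.** *Suppose $\delta(V)\ge\delta^*+2\gamma$.*

*(a) There is a constant $C$ such that, for large $n$, either $\Phi(V)=0$ or*
$$n^{-C}Z(V)\le\Phi(V)\le CZ(V).$$

*(b) For rational weights there is an FPRAS for $\Phi(V)$. If $\Phi(V)>0$, one can also sample from the distribution $w(M)/\Phi(V)$ within total variation distance $\varepsilon$, in time polynomial in the input size and $1/\varepsilon$.*

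**Theorem 3.** *Suppose $\delta(V)\ge\delta^D+2\gamma$. Let $x$ attain $h(V)$, and let $Q=\sum_e x_e\mathbf 1_e\mathbf 1_e^{\top}$. Then $\det Q=\Theta(1)$ and, uniformly in $G$ and $w$,*
$$\Phi(V)=(1+o(1))\,\frac{k}{\sqrt{\det Q}}\,\exp\big(h(V)-(1-1/k)n\big).$$

So the entropy determines the count up to a bounded factor. Section 7 shows that the entropy alone cannot do better, which answers the question from [12]. Theorem 3 also gives an asymptotic formula for the number of $K_k$-factors in every graph of minimum degree at least $(1-1/k+\gamma)n$.

### Method

Between $\delta^*$ and $\delta^D$ there are divisibility barriers, and every perfect matching may be forced to use one particular edge. We handle this with the lattice idea of Han [9], which builds on [11]. Divisibility obstructions lie in a coset group of bounded order, so a bounded number of edges corrects them and absorption does the rest. We turn this idea into a *local repair lemma* (Lemma 9), which compares the numbers of perfect and near-perfect matchings. The use of random samples and blow-ups in its proof follows Lang [13].

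Near-perfect matchings are counted by deleting an edge and rescaling, as in [3]. We carry this calculation one order further, and find that the first error term has mean exactly zero. Sampling against a recursive upper bound is an idea of Huber [10].

## 2. Good sets

The constants $c,C>0$ and all implied constants depend only on $F,d,\gamma,\Lambda$ unless indicated otherwise. For $y\in\mathbb R^U$ write $y(S)=\sum_{v\in S}y_v$.

Let $\delta_0=\delta^*$ for Theorem 2 and $\delta_0=\delta^D$ for Theorem 3. Thus $\delta(V)\ge\delta_0+2\gamma$. Call $U\subseteq V$ **good** if $\delta(U)\ge\delta_0+\gamma$ and $|U|\ge m_0$, where $m_0\in k\mathbb N$ is a sufficiently large constant.

Every large set $U$ with $\delta(U)\ge\delta^*+\gamma/4$ has a perfect fractional matching, even if $k\nmid|U|$. To see this, average over its subsets of size $k\lfloor|U|/k\rfloor$ and rescale.

**Lemma 4.**

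*(a) Let $v_1,\dots,v_t$ be uniformly random distinct vertices of $U$, with $t$ large. Conditionally on the value of any one $v_i$, the probability that $\delta(\{v_1,\dots,v_t\})<\delta(U)-\gamma/2$ is at most $\mathrm e^{-ct}$.*

*(b) Let $V=U_n\supset U_{n-k}\supset\dots\supset U_s$ be a random chain with $|U_m|=m$ and $s\ge m_0$. Suppose that, given the past, each vertex of $U_m$ is deleted next with probability $k/m+O(m^{-2})$. Then all the $U_m$ are good with probability at least $1-\mathrm e^{-cs}\ge1/2$.*

*Proof.* (a) Condition also on the vertices in $d$ given positions. Their relative degree in the sample has mean at least $\delta(U)-O(1/t)$. Exposing the other vertices one at a time gives martingale differences $O(1/t)$. Apply Azuma's inequality and a union bound over the positions.

(b) Put $l=r-d$. For a $d$-set $D$, let $\mathcal L_m$ be the family of $l$-subsets of $U_m$ forming an edge of $G$ with $D$. Let $X_m=|\mathcal L_m|/\binom ml$.

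Deleting a $k$-set $e$ destroys $\sum_{v\in e}\deg_{\mathcal L_m}(v)+O(m^{l-2})$ members of $\mathcal L_m$. This number has conditional mean $kl|\mathcal L_m|/m+O(m^{l-2})$. Also $\binom{m-k}l/\binom ml=1-kl/m+O(m^{-2})$. Hence $X_{m-k}-X_m$ is $O(1/m)$ and has conditional mean $O(m^{-2})$.

Fix $m$ and put $n_i=\min(2^im,n)$. For each $i$ with $n_i<n$, condition on the chain down to $U_{n_{i+1}}$. By Azuma's inequality, the probability that $X_{n_i}<X_{n_{i+1}}-\gamma2^{-i/4}/20$ for some $D\subseteq U_{n_{i+1}}$ is at most
$$(2^{i+1}m)^d\exp(-c2^{i/2}m).$$
If none of these events occurs, then $\delta(U_m)\ge\delta(V)-\gamma/3-O(1/m)$. Now sum over $i\ge0$ and $m\ge s$. ∎

**Lemma 5.** *Let $U$ be good and $m=|U|$. Every vertex of $H[U]$ has degree at least $cm^{k-1}$. Moreover, for $y\in\mathbb R^U$,*
$$\sum_{e\in H[U]}y(e)^2\ge cm^{k-1}\|y\|_2^2,\tag{1}$$
$$\sum_{e\in H[U]}y(e)_+\ge cm^{k-1}\|y\|_1\qquad\text{if }y(U)=0.\tag{2}$$

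*Proof.* Take a sample $S=\{v_1,\dots,v_t\}$ as in Lemma 4(a), with $t\le m_0$ a large constant, and let $S'=S\setminus\{v_1\}$. Say that the sample *succeeds* if both $H[S]$ and $H[S']$ have perfect fractional matchings. Conditionally on any one $v_i$, it fails with probability at most $1/(4t)$. Each $k$-set lies in $S$ with probability $O(m^{-k})$.

On success, $S$ contains an edge through $v_1$. Conditioning on $v_1$ gives the degree bound.

On success, subtracting the two fractional matchings gives
$$|y_{v_1}|=|y(S)-y(S')|\le\sum_{e\in H[S]}|y(e)|.$$
Square, apply Cauchy–Schwarz and take expectations to get (1).

If $y(U)=0$, then $\max\{y(S),y(S')\}=y(S')+(y_{v_1})_+$ has mean $\|y\|_1/(2m)$. Failure contributes at most $\sum_i\mathbb E\big[|y_{v_i}|\mathbf 1_{\rm fail}\big]\le\|y\|_1/(4m)$ to this mean. On success, the maximum is at most $\sum_{e\in H[S]}y(e)_+$. This gives (2). ∎

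## 3. The entropy maximizer

Define the convex function
$$\Psi_U(\lambda)=\sum_{e\in H[U]}w_e\,\mathrm e^{\lambda(e)}-\lambda(U),\qquad\lambda\in\mathbb R^U.$$

**Lemma 6.** *Let $U$ be good and $m=|U|$. Then $\Psi_U$ has a unique minimizer $\lambda$, and $\lambda_v=-\frac{k-1}k\log m+O(1)$ for every $v$. The entropy maximizer is $x_e=w_e\mathrm e^{\lambda(e)}=\Theta(m^{1-k})$, and*
$$\log Z(U)=\min\Psi_U-m.\tag{3}$$
*Furthermore, whenever $\|\lambda'-\lambda\|_\infty=O(1)$,*
$$0\le\Psi_U(\lambda')-\min\Psi_U=O\big(\|\nabla\Psi_U(\lambda')\|_2^2\big).\tag{4}$$

*Proof.* After a translation, it suffices to study
$$f(z)=m^{1-k}\sum_ew_e\mathrm e^{z(e)}-z(U).$$
Write $z=a\mathbf 1+y$ with $y(U)=0$, and put $P=m^{1-k}\sum_ew_e\mathrm e^{y(e)}$. By (2), $P\ge c\|y\|_1$. If $\|y\|_1\le m$, then the average of $|y(e)|$ over the edges is $O(1)$, so Jensen's inequality gives $P\ge cm$. Thus $P\ge c(m+\|y\|_1)$ in all cases.

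Consequently, $f(z)\le f(0)$ implies
$$c\,\mathrm e^{ka}(m+\|y\|_1)\le(C+a)m.$$
This forces $a=O(1)$ and $\|z\|_1=O(m)$. So a minimizer $z$ exists, and it is unique by (1). It satisfies
$$1=\mathrm e^{z_v}m^{1-k}\sum_{e\ni v}w_e\,\mathrm e^{z(e\setminus\{v\})}\qquad(v\in U).$$
The average of $|z(e\setminus\{v\})|$ over the edges at $v$ is $O(\|z\|_1/m)=O(1)$. Jensen's inequality and the degree bound therefore give $z_v\le C$ for all $v$. Substituting this upper bound into the same equation gives $z_v\ge-C$.

The stationarity equations say that $x$ is a perfect fractional matching. Any perfect fractional matching $x'$ has the same total weight as $x$, so
$$\sum_e x'_e\log(w_e/x'_e)=\sum_e x'_e\log(x_e/x'_e)-\lambda(U)\le-\lambda(U),$$
with equality only for $x'=x$. This proves (3).

Finally, by (1), the Hessian of $\Psi_U$ has all its eigenvalues between two positive constants on any cube of bounded side around $\lambda$. This gives (4). ∎

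For a good set $U$ with maximizer $x$, put
$$Q=\sum_ex_e\mathbf 1_e\mathbf 1_e^\top=I+A,\qquad B=I-Q^{-1}.$$
The matrix $A$ has zero diagonal, entries $O(1/m)$ and row sums $k-1$. Together with (1), this shows that the eigenvalues of $Q$ lie in $[c,k]$. Since $B=A-AQ^{-1}A$, the entries of $B$ are also $O(1/m)$. Since $\operatorname{tr}A=0$ and $\operatorname{tr}A^2=O(1)$, we have $\det Q=\Theta(1)$.

The cancellation we need is
$$\sum_ex_e\,\mathbf 1_e^\top B\mathbf 1_e=\operatorname{tr}(BQ)=\operatorname{tr}A=0.\tag{5}$$

**Lemma 7.** *If $e\in H[U]$ and both $U$ and $U'=U\setminus e$ are good, then*
$$\frac{w_eZ(U')}{Z(U)}=x_e\exp\Big(\tfrac12\mathbf 1_e^\top B\mathbf 1_e+O(m^{-2})\Big).$$

*Proof.* For $y\in\mathbb R^{U'}$ put
$$f(y)=\sum_{g\in H[U']}x_g\mathrm e^{y(g)}-y(U')=\Psi_{U'}(\lambda+y)+\lambda(U').$$
By (3),
$$\log\frac{w_eZ(U')}{x_eZ(U)}=\min f-\frac mk+k.$$
The edges through three given vertices have total $x$-weight $O(m^{-2})$. Inclusion–exclusion therefore gives
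$$f(0)=\frac mk-k+\tfrac12\mathbf 1_e^\top A\mathbf 1_e+O(m^{-2}),\qquad\partial_vf(0)=-(A\mathbf 1_e)_v+O(m^{-2}).$$

Let $y$ be the restriction of $B\mathbf 1_e$ to $U'$, so that $\|y\|_\infty=O(1/m)$. The edges through $v\in U'$ that meet $e$ have total weight $O(1/m)$. Hence
$$(\nabla^2f(0)\,y)_v=(QB\mathbf 1_e)_v+O(m^{-2})=(A\mathbf 1_e)_v+O(m^{-2}).$$
Taylor's theorem now gives $\|\nabla f(y)\|_\infty=O(m^{-2})$ and
$$f(y)=f(0)-\tfrac12\mathbf 1_e^\top AB\mathbf 1_e+O(m^{-2}).$$
By Lemma 6, the minimizers for $U$ and $U'$ differ by $O(1)$ in each coordinate. So (4) applies, and $\min f=f(y)+O(m^{-3})$. It remains to note that $A-AB=B$. ∎

## 4. A random deletion process

Start from $V$. If the current set $U$ is good and has size $m$, delete the edge $e\in H[U]$ with probability
$$p_U(e)=\frac km\,x_e\Big(1+\tfrac12\mathbf 1_e^\top B\mathbf 1_e\Big),$$
where $x$ and $B$ are computed for $U$. These numbers are positive, and they sum to 1 by (5). If $U$ is not good, delete a uniformly random $k$-set. Lemma 4(b) applies to this process.

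Let $s\in k\mathbb N$ with $m_0\le s\le n$, and put $N=n/k$ and $\sigma=s/k$. A **path** $\mathbf e$ is a sequence of $N-\sigma$ disjoint edges. It leaves an $s$-set $T=T(\mathbf e)$ uncovered. Call the path good if the set left by each of its initial segments is good.

By Lemma 7, the process follows a given good path with probability
$$P(\mathbf e)=\mathrm e^{O(1/s)}\,\frac{\sigma!}{N!}\,w(\mathbf e)\,\frac{Z(T)}{Z(V)}.\tag{6}$$
These probabilities sum to at least $1-\mathrm e^{-cs}$.

Lemma 4(b) also applies when the edges of a fixed perfect matching $M$ are deleted in random order. So the proportion $\pi(M)$ of orderings of $M$ that begin with a good path is at least $1-\mathrm e^{-cs}$. Therefore
$$\frac{\sigma!}{N!}\sum_{\mathbf e\text{ good}}w(\mathbf e)\Phi(T)=\sum_Mw(M)\pi(M)\ge(1-\mathrm e^{-cs})\Phi(V).\tag{7}$$
If the sum on the left is taken over all paths, the left side equals $\Phi(V)$.

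**Proposition 8.** *If $U$ is good and $k$ divides $|U|$, then $\Phi(U)\le CZ(U)$. If $\delta_0=\delta^D$, then also $\Phi(U)\ge cZ(U)$.*

*Proof.* For good sets $T$ of bounded size, $Z(T)=\Theta(1)$ and $\Phi(T)=O(1)$. When $\delta_0=\delta^D$ and $k$ divides $|T|$, we also have $\Phi(T)\ge c$. This proves the claim for bounded $|U|$.

For $U=V$, take $s=m_0$ and substitute (6) into (7). The same argument, with $\gamma/2$ in place of $\gamma$, applies to every large good $U$. ∎

## 5. Local repair and the proof of Theorem 2

**Lemma 9.** *For every $s$ there is $C_s$ such that the following holds for large $n$. Suppose $H$ has a perfect matching, and let $M$ be a matching missing at most $s$ vertices. Then some perfect matching contains all but at most $C_s$ edges of $M$.*

*Proof.* By Lemma 5, every vertex has degree at least $\alpha n^{k-1}$ for some constant $\alpha>0$. Put $\eta=\alpha/(4k)$. We choose a large constant $t$, then a much larger constant $b$, and finally take $n$ large.

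**Step 1: a blow-up inside $M$.** Order the vertices within each edge of $M$ at random. A random sequence of $t$ distinct edges of $M$ then gives a $t\times k$ array of vertices. Call the array *useful* if:

- each column is a good set; and
- all but at most $\eta n$ vertices form an edge of $H$ with some $k-1$ vertices of the array.

Each column is within total variation distance $o(1)$ of $t$ independent uniform vertices. Hence a given vertex violates the second condition with probability at most $(1-\alpha)^{\lfloor t/(k-1)\rfloor}+o(1)$. By Markov's inequality and Lemma 4(a), the array is useful with probability at least $1/2$. Fix the vertex orders so that at least half of all sequences are useful.

The *pattern* of an array is the $k$-graph on $[t]\times[k]$ that records the edges of $H$ lying within a single column. Some pattern $R$ is shared by $\Omega(n^t)$ useful sequences.

Erdős [5] proved that every large $t$-graph of positive density contains a complete $t$-partite $t$-graph with parts of size $b$. Split $M$ at random into $t$ classes, keep the sequences whose $i$th term lies in the $i$th class for all $i$, and apply this theorem. We obtain disjoint $M_1,\dots,M_t\subseteq M$, each of size $b$, such that every sequence in $M_1\times\dots\times M_t$ is useful and has pattern $R$.

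Let $V_{ij}$ consist of the $j$th vertices of the edges in $M_i$, and let $K=\bigcup V_{ij}$. Then $H[K]$ contains the complete blow-up of $R$ with classes $V_{ij}$.

**Step 2: the coset group.** Let $L\subseteq\mathbb Z^{tk}$ be the lattice generated by the indicator vectors of the edges of $R$. Let $\Gamma=\mathbb Z^{tk}/L$. By (1), applied to each column, $L$ has full rank. So $q=|\Gamma|$ is finite and bounded in terms of $t$ and $k$.

For $S\subseteq K$, let $\mathbf i(S)=(|S\cap V_{ij}|)_{ij}$, and let $[S]\in\Gamma$ be its residue. For any fixed $\ell$ and all sufficiently large $b$:

$(*)$ *If $S\subseteq K$, $|K\setminus S|\le\ell$ and $[S]=0$, then $H[S]$ has a perfect matching.*

Indeed, by Lemma 6, $R$ has a perfect fractional matching $z$ that is positive on every edge. Fix one such $z$ for each possible $R$. The vector $\mathbf i(S)-\sum_e\lfloor bz_e\rfloor\mathbf 1_e$ lies in a finite subset of $L$ that does not depend on $b$. It is therefore an integer combination of edges with bounded coefficients. For large $b$, this expresses $\mathbf i(S)$ as a nonnegative integer combination of edges of $R$, which proves $(*)$.

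**Step 3: a residue for every vertex.** Split $K$ into $b$ disjoint useful arrays. Call a vertex *attached* if, for at least $b/2$ of these arrays, it forms an edge with $k-1$ vertices of the array. All but at most $2\eta n$ vertices are attached.

For each attached $u$, choose $\psi(u)\in\Gamma$ such that at least $b/(2q)$ disjoint sets $S\subseteq K$ satisfy $S\cup\{u\}\in H$ and $[S]=\psi(u)$. Extend $\psi$ additively to sets of attached vertices.

Call an edge of $M$ *spare* if it avoids $K$ and all its vertices are attached. Spare edges cover all but $2k\eta n+O(1)$ vertices.

A *detour* for $v\in V$ is an edge $g\ni v$ whose other vertices lie in distinct spare edges $f_1,\dots,f_{k-1}$, none of which contains $v$. Its residue is $\psi\big((f_1\cup\dots\cup f_{k-1})\setminus g\big)$. Every vertex has at least
$$(\alpha-2k\eta)n^{k-1}-O(n^{k-2})\ge\alpha n^{k-1}/3$$
detours. Let $\varphi(v)$ be their most common residue, and extend $\varphi$ additively to sets. There are $\Omega(n^{k-1})$ detours of residue $\varphi(v)$, so we can choose one that avoids any bounded family of spare edges.

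**Step 4: correcting the residue.** By the pigeonhole principle, any $q$ elements of $\Gamma$ have a nonempty zero-sum subsequence. So every finite sequence in $\Gamma$ has a subsequence of length less than $q$ with the same sum.

Apply this to the edges of a perfect matching of $H$. We obtain a matching $M_0$ with $|M_0|<q$ and $\varphi(V(M_0))=\varphi(V)$.

Delete from $M$ the edges meeting $V(M_0)$. Then delete fewer than $q$ further edges so that the remaining matching $M'$ satisfies $\varphi(V(M'))=0$. The set $T$ left uncovered by $M_0\cup M'$ satisfies
$$\varphi(T)=0,\qquad|T|\le s+k(k+1)q.$$
Choose sets $M_i'\subseteq M_i\cap M'$ of a common size that is divisible by $q$ and at least $b-(k+2)q$. The set $K'$ of all their vertices has $[K']=0$.

**Step 5: absorption.** For each $v\in T$ choose a detour of residue $\varphi(v)$. Use only spare edges in $M'$, and use none twice. Replace these spare edges by the detours. This covers $T$ and uncovers a set $T'$ of $(k-1)^2|T|$ attached vertices outside $K$, with $\psi(T')=\varphi(T)=0$.

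Greedily match each $u\in T'$ with a $(k-1)$-subset of $K'$ of residue $\psi(u)$, keeping these subsets disjoint. This is possible once $b/(2q)>|K\setminus K'|+(k-1)|T'|$, and the right side is bounded independently of $b$.

The unused part $S$ of $K'$ has $[S]=[K']-\psi(T')=0$. Also $|K\setminus S|$ is bounded independently of $b$. By $(*)$, $H[S]$ has a perfect matching. Replacing $\bigcup_iM_i'$ by the new edges gives a perfect matching of $H$. Only boundedly many edges of $M$ were discarded. ∎

**Proof of Theorem 2(a).** The upper bound is Proposition 8.

For the lower bound, take $s=m_0$, and let $\Phi_s$ be the total weight of the matchings missing exactly $s$ vertices. Summing (6) over good paths and using $Z(T)=O(1)$ gives $\Phi_s\ge cZ(V)$.

If $\Phi(V)>0$, Lemma 9 maps each such matching to a perfect matching that differs from it in $O(1)$ edges. This map is at most $n^{O(1)}$-to-one and changes weights by a bounded factor. Hence $\Phi_s\le n^{O(1)}\Phi(V)$. ∎

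**Proof of Theorem 2(b).** Choose $s=O(\log(2/\varepsilon))$ with $s\in k\mathbb N$, $s\ge m_0$ and $\mathrm e^{-cs}\le\varepsilon/4$. On sets of size $O(s)$, dynamic programming over subsets counts and samples exactly, using $2^{O(s)}=\operatorname{poly}(1/\varepsilon)$ arithmetic operations. So we may assume that $n$ is large and $n>s$.

Goodness can be tested in polynomial time. By Lemma 6, the minimizer of $\Psi_U$ for a good $U$ lies in a known cube on which the Hessian has bounded condition number. So projected gradient descent converges geometrically. We can therefore compute in polynomial time a probability distribution $\tilde p_U=(1+O(1/n))p_U$ with dyadic rational values.

Run the process with $\tilde p_U$ down to size $s$. If it reaches a set that is not good, put $X=0$. Otherwise, let $\tilde P(\mathbf e)=\Theta(P(\mathbf e))$ be the probability of the path taken, and compute
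$$X=\frac{\sigma!\,w(\mathbf e)\,\Phi(T)}{N!\,\tilde P(\mathbf e)}.$$
By (7),
$$(1-\varepsilon/4)\Phi(V)\le\mathbb EX\le\Phi(V).$$
By (6) and Proposition 8, $0\le X\le CZ(V)$.

If $\Phi(V)=0$, then $X=0$ always. Otherwise, part (a) gives $\operatorname{Var}X\le n^{O(1)}(\mathbb EX)^2$. By Chebyshev's inequality, the mean of $n^{O(1)}\varepsilon^{-2}$ independent trials is $(1\pm\varepsilon)\Phi(V)$ with probability at least $3/4$.

To sample, compute an upper bound $X^*=O(Z(V))$ for $X$, and accept a trial with probability $X/X^*$. Complete an accepted path by an exact weighted sample on $T$. The output has probability proportional to $w(M)\pi(M)$, so it is within total variation distance $\varepsilon/4$ of the target. Each trial is accepted with probability $n^{-O(1)}$, so $n^{O(1)}\log(2/\varepsilon)$ trials suffice. ∎

Taking $F$ to be an edge and $w\equiv1$ proves Theorem 1.

## 6. Proof of Theorem 3

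Now $\delta_0=\delta^D$, and $x,Q,A,B$ refer to $V$.

Multiplying each $w_e$ by $\prod_{v\in e}z_v$, with all $z_v>0$, multiplies both $\Phi(U)$ and $Z(U)$ by $\prod_{v\in U}z_v$. So we may assume that $w=x$, and then $Z(V)=\mathrm e^{N-n}$. The earlier results apply through the bounded weights $n^{k-1}x_e$. In particular, for good $U$, every coordinate of the minimizer of $\Psi_U$ is now $\frac{k-1}k\log(n/|U|)+O(1)$.

**Step 1: deleting a few edges.** Fix $s=k\sigma$. Let $|V\setminus U|\le s$, with $|U|$ divisible by $k$. Then $\Psi_U(0)=N+O_s(1)$ and $\|\nabla\Psi_U(0)\|_1=O_s(1)$, and the minimizer has bounded coordinates. By convexity, $\min\Psi_U=\Psi_U(0)+O_s(1)$. Proposition 8 gives
$$\Phi(U)=\exp\big(\Psi_U(0)-|U|+O_s(1)\big)=\Theta_s(Z(V)).$$

Let $M$ be a random perfect matching of $H[U]$, chosen with probability proportional to its weight. Take $\mathcal A\subseteq H[U]$ and $|\tau|\le1$, and multiply the weights in $\mathcal A$ by $\mathrm e^\tau$. Apply Proposition 8 to the new weights, bounding the minimum in (3) by the value at $0$. This gives
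$$\mathbb E\,\mathrm e^{\tau|M\cap\mathcal A|}\le C_s\exp\Big((\mathrm e^\tau-1)\sum_{e\in\mathcal A}x_e\Big).$$
Jensen's inequality with $\tau=\pm n^{-1/2}$ yields $\mathbb E|M\cap\mathcal A|=\sum_{e\in\mathcal A}x_e+O_s(\sqrt n)$. Since $\mathcal A$ is arbitrary and $\mathbb P(e\in M)=x_e\Phi(U\setminus e)/\Phi(U)$, we get
$$\sum_{e\in H[U]}x_e\,|\Phi(U\setminus e)-\Phi(U)|=O_s(\sqrt n)\,Z(V).$$
Telescoping along sequences of $\sigma$ disjoint edges, and using $\sum_ex_e=N$, gives
$$\sum_{|T|=s}\Phi(T)\,|\Phi(V\setminus T)-\Phi(V)|=O_s(n^{-1/2})\binom N\sigma Z(V).\tag{8}$$

From now on, let $s=s(n)\to\infty$ so slowly that every term $O_s(n^{-1/2})$ in this section is $O(1/s)$.

**Step 2: reduction to a small random set.** We have
$$\sum_{T\text{ good}}Z(T)\Phi(V\setminus T)=\frac1{(N-\sigma)!}\sum_{\mathbf e:\ T(\mathbf e)\text{ good}}w(\mathbf e)Z(T),$$
where $T$ ranges over $s$-sets. By (6), good paths contribute $(1+o(1))\binom N\sigma Z(V)$. By Proposition 8 and (7), the other paths contribute $O(\mathrm e^{-cs})\binom N\sigma Z(V)$. Using (8) and $Z(T)=O(\Phi(T))$, we conclude that
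$$\Phi(V)\sum_{T\text{ good}}Z(T)=(1+o(1))\binom N\sigma Z(V).$$

For an $s$-set $T$ define
$$f_T(y)=(n/s)^{k-1}\sum_{e\in H[T]}x_e\mathrm e^{y(e)}-y(T)-\sigma.$$
Put $Y(T)=\min f_T$ if $T$ is good, and $Y(T)=-\infty$ otherwise. For good $T$, (3) gives $Z(T)=(s/\mathrm en)^{s-\sigma}\mathrm e^{Y(T)}$. By Stirling's formula,
$$\binom ns(s/\mathrm en)^{s-\sigma}\sim k^{-1/2}\binom N\sigma.\tag{9}$$
Hence, for a uniformly random $s$-set $T$,
$$\frac{\Phi(V)}{Z(V)}=(1+o(1))\frac{\sqrt k}{\mathbb E\,\mathrm e^{Y(T)}}.\tag{10}$$
It remains to prove that $\mathbb E\,\mathrm e^{Y(T)}=\sqrt{\det Q/k}+o(1)$.

**Step 3: $Y$ is nearly a quadratic form.** Let $J$ be the all-ones matrix, and put
$$A_0=A-(k-1)J/n,\qquad B_0=I-(I+A_0)^{-1}=B-(1-1/k)J/n.$$
Both matrices annihilate $\mathbf 1$ and have entries $O(1/n)$. Also $\det(I+A_0)=\det Q/k$.

We may generate $T$ from independent uniform vertices $v_1,\dots,v_s$. With probability $1-o(1)$ they are distinct and form a good set. Let $\mu$ be the uniform probability vector on $V$, let $\hat\mu$ be the empirical distribution of the $v_i$, and put
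$$\nu=\hat\mu-\mu,\qquad y=-nB_0\nu.$$
Then $\|y\|_\infty=O(1)$, $y(V)=0$ and $(I+A_0)y=-nA_0\nu$.

A *form of degree $l$* is a quantity $\int\kappa\,d\nu^{l}$, where $\kappa$ is a deterministic function on $V^l$ bounded by a constant. For bounded $l$, its second moment is $O(s^{-l})$. To see this, expand the square using $\nu=s^{-1}\sum_i(\mathbf 1_{v_i}-\mu)$. Terms in which some index occurs exactly once have mean zero, and only $O(s^l)$ other terms remain.

Degrees add under multiplication of forms, and each $y_v$ is a form of degree 1. In particular,
$$\mathbb E\int y^4\,d\hat\mu=O(s^{-2}),\qquad\text{and hence}\qquad\mathbb E\int|y|^3\,d\hat\mu=O(s^{-3/2}).$$

Let $W(u_1,\dots,u_k)=n^{k-1}x_e/(k-1)!$ if $e=\{u_1,\dots,u_k\}$ is an edge, and let $W=0$ otherwise. Then $W$ is bounded and symmetric, and
$$\int W(u,\cdot)\,d\mu^{k-1}=1,\qquad(k-1)\int W(u,v,\cdot)\,d\mu^{k-2}=nA_{uv}.$$
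Restricting $y$ to $T$, we have
$$f_T(y)=\sigma\Big(\int W\mathrm e^{y_{u_1}+\dots+y_{u_k}}\,d\hat\mu^k-1\Big)-s\,y^\top\nu,$$
$$\partial_vf_T(y)=\int W(v,\cdot)\,\mathrm e^{y_v+y_{u_2}+\dots+y_{u_k}}\,d\hat\mu^{k-1}-1.$$
Substitute $\hat\mu=\mu+\nu$. Expand the exponential to second order in $f_T$ and to first order in $\partial_vf_T$.

In $\partial_vf_T(y)$ the constant term vanishes, and the linear term is $\big(nA_0\nu+(I+A_0)y\big)_v=0$. What remains is a bounded sum of forms of degree at least 2, plus $O(y_v^2+\int y^2\,d\hat\mu)$. So
$$\|\nabla f_T(y)\|_2^2=s\int(\partial_vf_T(y))^2\,d\hat\mu(v)$$
is at most $s$ times a bounded sum of forms of degree at least 4. It therefore tends to zero in probability.

In $f_T(y)$ the constant and linear terms vanish. The quadratic term is
$$s\Big(\frac n2\nu^\top A_0\nu+y^\top A_0\nu+\frac1{2n}y^\top(I+A_0)y\Big)=\frac{sn}2\,\nu^\top B_0\nu=:Y_1.$$
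What remains is $s$ times a bounded sum of forms of degree at least 3, plus $O(s\int|y|^3\,d\hat\mu)$. This also tends to zero in probability.

For good $T$, the minimizer of $f_T$ has bounded coordinates, so (4) applies. We conclude that $Y(T)-Y_1\to0$ in probability.

**Step 4: Gaussian comparison.** We use Lindeberg's replacement method. Write
$$Y_1=\frac1{2s}\sum_{i,j}X_i^\top B_0X_j,\qquad X_i=\sqrt n\,(\mathbf 1_{v_i}-\mu).$$
Let $Y_2$ be the same expression with the $X_i$ replaced by independent centred Gaussian vectors of the same covariance $I-J/n$. In both expressions, the terms with $i=j$ contribute $\frac12\operatorname{tr}B_0+o(1)$ in probability, by Chebyshev's inequality.

In the sum over $i\ne j$, replace the vectors one at a time. For any intermediate sequence $(\xi_j)$, this sum is affine in $\xi_i$, with linear part
$$\Delta_i=\frac1s\sum_{j\ne i}\xi_i^\top B_0\xi_j.$$
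Each summand has bounded fourth moment, since the entries of $B_0$ are $O(1/n)$. Given $\xi_i$, the summands are independent and centred. Hence $\mathbb E\Delta_i^4=O(s^{-2})$.

Let $g$ be a fixed bounded function with three bounded derivatives. A replacement preserves the first two moments of $\Delta_i$ given the other vectors. By Taylor's theorem, it changes the expectation of $g$ by $O(s^{-3/2})$. Summing over the $s$ replacements and using Step 3,
$$\mathbb Eg(Y(T))=\mathbb Eg(Y_2)+o(1).\tag{11}$$

The variable $Y_2$ is distributed as $\frac12\xi^\top B_0\xi$ for a standard Gaussian vector $\xi$. The eigenvalues of $B_0$ are at most $1-1/k$, and their sum and sum of squares are $O(1)$. So
$$\mathbb E\,\mathrm e^{pY_2}=\det(I-pB_0)^{-1/2}=O(1)\qquad(1\le p\le1+1/k).$$
Thus $\mathrm e^{Y_2}$ is uniformly integrable, and $\mathbb E\,\mathrm e^{Y_2}=\sqrt{\det Q/k}$.

**Step 5: uniform integrability of $\mathrm e^{Y(T)}$.** Let $T$ be a uniform $s$-set, and put $\rho(T)=\Phi(T)/\mathbb E\Phi(T)$. We have $\sum_T\Phi(T)=(1+O_s(1/n))\binom N\sigma$. By (9), $\mathbb E\Phi(T)=\Theta\big((s/\mathrm en)^{s-\sigma}\big)$.

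For good $T$, Proposition 8 therefore gives $\rho(T)=\Theta(\mathrm e^{Y(T)})$, and so $\log\rho(T)\le f_T(0)+O(1)$. For every $T$ we have $\Phi(T)\le s^{s-\sigma}(Cn^{1-k})^\sigma$, so $\log\rho(T)\le Cs$. Also $|f_T(0)|=O(s)$.

Let $\mathbb P'$ be the distribution with density $\rho$. Then
$$\mathbb E[\rho\log\rho]=\mathbb E'\log\rho\le O(1)+\mathbb E'f_T(0)+O(s)\,\mathbb P'(T\text{ is not good}).$$

By (8), $\mathbb P'$ is within total variation distance $O_s(n^{-1/2})$ of the distribution proportional to $\Phi(T)\Phi(V\setminus T)$. The latter is the law of the union of $\sigma$ random edges of a weighted random perfect matching. Lemma 4(b) gives $\mathbb P'(T\text{ is not good})=O(1/s)$.

Under $\mathbb P'$, the set $T$ is the union of $\sigma$ independent edges of law $x/N$, conditioned on being disjoint. Disjointness has probability $1-O_s(1/n)$. Drop this conditioning, and choose $k$ of the $s$ vertex positions independently at random. With probability $1-O(1/s)$ they belong to distinct edges, and in that case they hold independent uniform vertices. Since $\int W\,d\mu^k=1$, it follows that
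$$\mathbb E'f_T(0)=\sigma\,\mathbb E'\Big[\int W\,d\hat\mu^k-1\Big]=O(1).$$

So $\mathbb E[\rho\log\rho]=O(1)$. Hence $\rho$ is uniformly integrable, and so is $\mathrm e^{Y(T)}=O(\rho)$. Applying (11) to smooth truncations of the exponential gives
$$\mathbb E\,\mathrm e^{Y(T)}=\sqrt{\det Q/k}+o(1).$$
Together with (10), this proves Theorem 3. ∎

## 7. Sharpness

In this section $F$ is an edge, $k\ge3$ and $w\equiv1$.

**The polynomial loss in Theorem 2(a) is necessary.** Fix $S\subseteq V$ of odd size $n/2+O(1)$. Take all $k$-sets meeting $S$ in an even number of vertices, and add one edge $e$ meeting $S$ in an odd number. The minimum codegree is $n/2-O(1)$, well above $n/k$. Perfect matchings exist, and all of them contain $e$. By Proposition 8 and Lemma 7,
$$0<\Phi(V)=\Phi(V\setminus e)=O(n^{1-k})Z(V).$$

**The entropy alone does not determine $\Phi(V)$ up to $1+o(1)$.** Since $\operatorname{tr}A_0=-(k-1)$,
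$$\log\det Q=\log k-(k-1)-\Theta(\operatorname{tr}A_0^2).$$
Let $V=\mathbb Z_n$ with $4k\mid n$. Let $H_1$ consist of the $k$-sets not contained in one residue class modulo 4. It is invariant under translations. Form $H_2$ by replacing its translation orbits of size $n$ with equally many orbits of $k$-sets of that size, chosen uniformly at random.

Both hypergraphs are regular of the same degree $D$. So in both cases $x_e=1/D$ and $h=(n/k)\log D$.

By Hoeffding's inequality, with high probability all codegrees of $H_2$ are $(1-4^{1-k}+o(1))n$. Both hypergraphs then have minimum codegree at least $(3/4-o(1))n$, so Theorem 3 applies for every $d$.

The pair degrees of $H_2$ are asymptotically equal, so $\operatorname{tr}A_0^2=o(1)$. In $H_1$, the pair degrees within and between residue classes differ by a constant factor, so $\operatorname{tr}A_0^2=\Omega(1)$. By Theorem 3, the ratio of the two counts stays bounded away from 1, although the entropies are equal.

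The boundary case $\delta=1-(1-1/k)^{k-d}$ of Theorem 1 is not treated here.
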